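\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemm}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\let\leq\leqslant
\let\geq\geqslant
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\hh}{\mathsf h}
\newcommand{\vv}{\mathsf v}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bz}{\boldsymbol\zeta}

\begin{document}

\noindent{\LARGE\bf Proof of the thermodynamic Bethe ansatz for\\ nested spin chains\par}
\begin{center}
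Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We prove that the thermodynamic Bethe ansatz equations give the free energy, at every
temperature, of the spin chains built on rectangular evaluation modules over the Yangian
$Y(\gl_n)$, including the Heisenberg chain. We deduce the ground state energy and the
low-temperature specific heat predicted by conformal field theory.

\section{Introduction}

In this paper we determine the free energy of the integrable spin chains built on rectangular
evaluation modules over the Yangian $Y(\gl_n)$. These are the models that the nested Bethe ansatz
was designed to solve \cite{Su,KR}. For a chain of fixed length the method is well developed.
The nested Bethe vectors are known explicitly \cite{TV,KT}, see \cite{GMS,LPR} for recent work.
They give eigenvectors of all transfer matrices \cite{MTV1}, and for chains of vector
representations the Bethe ansatz describes the entire spectrum \cite{MTV2,CLV}.

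The physical properties of a long chain, however, are governed by sums over exponentially many
Bethe vectors, and formulae for individual vectors do not evaluate such sums. The expected answer
is given by the thermodynamic Bethe ansatz, which goes back to \cite{YY2}. For instance, let
$H=\sum_{j=1}^L(P^{(j,j+1)}-1)$ be the Hamiltonian of the periodic Heisenberg chain on
$(\C^2)^{\otimes L}$, where $P$ is the flip. In 1971 Gaudin \cite{Ga} and Takahashi \cite{Ta}
predicted that
\begin{equation}\label{GT1}
\lim_{L\to\infty}\frac1L\log\tr e^{-\beta H}
=2\beta\log2+\int_\R s(x)\log\bigl(1+Y_1(x)\bigr)\,dx,\qquad s(x)=\frac1{2\cosh\pi x},
\end{equation}
where $Y_0=0$ and $Y_1,Y_2,\dots$ solve the infinite system
\begin{equation}\label{GT2}
\log Y_m=-2\pi\beta\,\delta_{m1}\,s+s*\log\bigl((1+Y_{m-1})(1+Y_{m+1})\bigr).
\end{equation}
The prediction was extended to higher spin in \cite{Ba} and to higher rank in \cite{Jo,BR}.
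Its derivation rests on the string hypothesis for the Bethe roots, which is false if taken
literally \cite{EKS}. A second derivation uses the quantum transfer matrix \cite{Sz} and the
fusion relations, see \cite{Kl,KSS,Ts} and the review \cite{KNS}. It replaces the string
hypothesis by an assumption on the zeros of infinitely many eigenvalues.

The rigorous results known to us are the following. The thermodynamic Bethe ansatz is proved for
the Bose gas, where no strings occur \cite{DLP}. For the spin-$\frac12$ chain the ground state is
understood \cite{YY1,Ko}, and the quantum transfer matrix formula for the free energy is proved at
sufficiently high temperature \cite{GGKS}, see also \cite{FGK} for low temperature.
Existence and uniqueness of solutions is known for a class of finite systems similar to
\eqref{GT2}, see \cite{HR}. We are not aware of a proof of \eqref{GT1} for all $\beta$, or of
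a proof of its analogue for higher spin or higher rank.

Our principal result, Theorem \ref{mainth}, proves the thermodynamic Bethe ansatz for every $n$,
every rectangular evaluation module, all temperatures, both signs of the coupling, and arbitrary
magnetic fields. The Hamiltonian can be any real linear combination of the local conserved charges.
Theorem \ref{lowth} gives the ground state energy of the antiferromagnetic chain and shows that
its specific heat is asymptotically linear in the temperature. If the rectangle has $\ell$ columns,
the slope is the one predicted in \cite{Af,BCN} for the central charge $\ell(n^2-1)/(\ell+n)$.

The proof does not locate any Bethe roots. It has three steps. First, we use quantum transfer
matrices of a fixed size with small inhomogeneities. Their leading eigenvalues satisfy the required
assumption on zeros, and they determine all Taylor coefficients of the free energy at infinite
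temperature. Second, we write the integral equations in a form that obeys a maximum principle, and
show that the solution is analytic in all real couplings. Third, the free energy is analytic as
well by a theorem of Araki \cite{Ar}, so the two functions agree everywhere. The passage from
fusion relations to integral equations is taken from \cite{Kl,KSS}, the use of inhomogeneities to
generate higher charges from \cite{KS}, and the dilogarithm computation in Section \ref{prooflow}
is a rigorous version of the one in \cite{Ba,BR}.

We treat only the rational case. The rectangular shape is needed to make the $R$-matrix unitary,
and hence the charges self-adjoint. We do not prove that the Bethe roots of typical eigenvectors
form strings, nor that the chain has a conformal scaling limit. It would be interesting to know
whether the combinatorial formulae of \cite{TV,KT}, applied to the leading eigenvector in
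Proposition \ref{lead}, can give thermal correlation functions.

\section{Notations}\label{notation}

Fix $n\geq2$. Superscripts in parentheses indicate the tensor factors in which an operator acts,
$P$ is the flip of two equal factors, and $i=\sqrt{-1}$. Let $E_{ab}\in\End\C^n$ be the matrix
units, $e_{ab}$ the standard generators of $\gl_n$, and $R(u)=1+P/u$. The Yangian $Y(\gl_n)$ is
generated by the coefficients of a matrix series $T(u)=\sum E_{ab}\otimes T^a_b(u)$ subject to
\begin{equation}\label{RTT}
R^{(12)}(u-v)\,T^{(1)}(u)\,T^{(2)}(v)=T^{(2)}(v)\,T^{(1)}(u)\,R^{(12)}(u-v).
\end{equation}
We use the coproduct $T^a_b(u)\mapsto\sum_cT^a_c(u)\otimes T^c_b(u)$. For a $\gl_n$-module $W$, set
$\Omega_W=\sum E_{ab}\otimes e_{ba}\in\End(\C^n\otimes W)$. On the evaluation module $W(z)$ the
matrix $T(u)$ acts as $1+\Omega_W/(u-z)$.

For $0\leq a\leq n$ and $m\geq0$, let $W^a_m$ be the irreducible $\gl_n$-module whose Young diagram
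is the rectangle with $a$ rows and $m$ columns. We equip it with a $U(n)$-invariant scalar product.
For $W=W^a_m$, set
\[
W[z]=W\Bigl(z+\frac{m-a}2\Bigr),\qquad X_W=\Omega_W-\frac{m-a}2.
\]
The eigenvalues of $\Omega_W$ belong to $\{m,-a\}$, so $X_W^2$ is a scalar. On $W[z]$ the matrix
$T(u)$ is proportional to $u-z+X_W$. The Grothendieck ring of finite-dimensional
$Y(\gl_n)$-modules is commutative, and for $1\leq a<n$, $m\geq1$ the relation
\begin{equation}\label{Tsys}
W^a_m[z+\tfrac12]\;W^a_m[z-\tfrac12]=W^a_{m+1}[z]\;W^a_{m-1}[z]+W^{a+1}_m[z]\;W^{a-1}_m[z]
\end{equation}
holds in this ring, see \cite{BR,KNS}.

Fix a diagonal matrix $g$ with positive entries and $\det g=1$. It encodes the magnetic fields.
Let $\chi^a_m>0$ be its trace on $W^a_m$. Then $\chi^a_0=\chi^0_m=\chi^n_m=1$, and \eqref{Tsys} gives
\begin{equation}\label{Qsys}
(\chi^a_m)^2=\chi^a_{m+1}\chi^a_{m-1}+\chi^{a+1}_m\chi^{a-1}_m.
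\qquad\text{Set}\quad
y^a_m=\frac{\chi^a_{m+1}\chi^a_{m-1}}{\chi^{a+1}_m\chi^{a-1}_m}\,.
\end{equation}

For the rest of the paper fix $1\leq p<n$ and $\ell\geq1$, and set $V=W^p_\ell$. We recall the
fusion procedure, see \cite{KRS} and \cite[Chapter~6]{Mo}. Realize $V$ as the highest component of
$(\Lambda^p\C^n)^{\otimes\ell}\subset(\C^n)^{\otimes p\ell}$. Label the factors $\C^n$, column by
column, by the boxes $(k,j)$ of the rectangle, and set $c_{kj}=j-k-(\ell-p)/2$. The ordered product
of the matrices $T^{(kj)}(u+c_{kj})$ preserves $V$. Its restriction $T_V(u)$ to $V$ has the
following properties.
\begin{itemize}
\item[(F1)] On a tensor product of modules, $T_V(u)$ acts as the ordered product of its actions on
the factors.
\item[(F2)] If $v\in V$ and $w\in W(z)$ are highest vectors and $w$ has weight
$(\Lambda_1,\dots,\Lambda_n)$, then $T_V(u)$ multiplies $v\otimes w$ by
$\prod_{k,j}\bigl(1+\Lambda_k/(u+c_{kj}-z)\bigr)$.
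\item[(F3)] On $\C^n(z)$, the operator $T_V(u)$ is proportional to $u-z+X_V$.
\end{itemize}
Since $R(u)R(-u)$ and $X_V^2$ are scalars, (F3) and \eqref{RTT} imply
\begin{equation}\label{RLL}
(v-u+X_V)\,T(v)\,T_V(u)=T_V(u)\,T(v)\,(v-u+X_V).
\end{equation}

A \emph{family} is a collection $f=(f^a_m)$ of continuous functions on $\R$, where $1\leq a<n$ and
$m\geq1$. Operations on families and inequalities between them are componentwise. Define
\[
(\hh f)^a_m=f^a_{m+1}+f^a_{m-1},\qquad (\vv f)^a_m=f^{a+1}_m+f^{a-1}_m,
\]
where the components with $m=0$, $a=0$ or $a=n$ are taken to be zero. The operators $\hh$ and $\vv$
commute. Let $\cB$ be the complex Banach space of families with
$\|f\|=\sup_{a,m,x}|f^a_m(x)|<\infty$. We call a family $\tau$ \emph{admissible} if
$\tau-\log\chi\in\cB$.

We write $*$ for the convolution on $\R$ and set
\begin{equation}\label{seps}
s(x)=\frac1{2\cosh\pi x},\qquad
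\eps_m(x)=\sum_{j=1}^{\min(m,\ell)}\frac{2r_j}{r_j^2+x^2},\qquad r_j=\frac{m+\ell+1}2-j .
\end{equation}
Note that $\int s=1/2$. Since $r_j\geq1/2$, the functions $\eps_m$ are holomorphic and bounded,
uniformly in $m$, for $|\operatorname{Im}x|\leq1/4$. The polynomials
$f_{m,\ell}(q)=\sum_{j=1}^{\min(m,\ell)}q^{m+\ell+1-2j}$ satisfy
\begin{equation}\label{green}
(q+q^{-1})f_{m,\ell}-f_{m+1,\ell}-f_{m-1,\ell}=\delta_{m\ell}.
\end{equation}
The Fourier transforms $\int f(x)e^{i\omega x}dx$ of $s$ and $\eps_m$ are $1/(q+q^{-1})$ and
$2\pi f_{m,\ell}(q)$, where $q=e^{-|\omega|/2}$. Hence
\begin{equation}\label{epsrel}
\eps_m-s*(\eps_{m+1}+\eps_{m-1})=2\pi\delta_{m\ell}\,s.
\end{equation}

\section{Fusion property}

Set
\[
\psi_m(u)=\prod_{j=1}^\ell\frac{u+j-(\ell+1-m)/2}{u+j-(\ell+1+m)/2}
=\prod_{j=1}^{\min(m,\ell)}\frac{u+r_j}{u-r_j},\qquad
\varphi^a_m(u)=\prod_{k=1}^{\min(a,p)}\psi_m\Bigl(u+\frac{a+p+1}2-k\Bigr).
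\]
Then $\frac d{dx}\log\psi_m(ix)=i\eps_m(x)$, and
\begin{equation}\label{phirel}
\varphi^a_m(u+\tfrac12)\,\varphi^a_m(u-\tfrac12)=\varphi^a_{m+1}(u)\,\varphi^a_{m-1}(u)
=\psi_m(u)^{\delta_{ap}}\,\varphi^{a+1}_m(u)\,\varphi^{a-1}_m(u).
\end{equation}
The first equality follows from the first formula for $\psi_m$. The second one is \eqref{green}
with $(m,\ell)$ replaced by $(a,p)$.

Write the action of $T_V(u)$ on $W^a_m[z]$ as $\varphi^a_m(u-z)R^a_m(u-z)$, where
$R^a_m(u)\in\End(V\otimes W^a_m)$. This operator commutes with $\gl_n$, and by (F2) it fixes the
product of the highest vectors. In particular, $R^a_m=1$ if $W^a_m$ is one-dimensional.

\begin{lemm}\label{Rlemma}
The operator $R^a_m(u)$ is unitary for $u\in i\R$. For $|\operatorname{Re}u|\leq3/4$ it is
holomorphic and invertible, and $\|R^a_m(u)^{\pm1}\|\leq9^{\dim V}$. Furthermore, $R^p_\ell(0)=P$.
\end{lemm}

\begin{proof}
We use the tensor product graph argument of \cite{KRS}. Let $W=W^a_m$, $R=R^a_m(u)$, and let
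$C=\sum e_{bc}\otimes e_{cb}$ act on $V\otimes W$. Taking $z=0$ and $v=u$ in \eqref{RLL} gives
\begin{equation}\label{XXR}
X_V(u+X_W)\,R=R\,(u+X_W)X_V
\end{equation}
on $\C^n\otimes V\otimes W$. The operator $X_VX_W+X_WX_V$ differs from $(X_V+X_W)^2$ by a scalar,
so it commutes with $R$. Also $[X_V,X_W]=[C,X_V]$. Therefore
\[
\bigl(uX_V+\tfrac12[C,X_V]\bigr)R=R\bigl(uX_V-\tfrac12[C,X_V]\bigr).
\]
By the Littlewood--Richardson rule, a product of two rectangular modules is multiplicity free.
Thus $V\otimes W$ is an orthogonal sum of at most $\dim V$ distinct irreducible components $\mu$,
on which $R$ and $C$ act by scalars $\rho_\mu$ and $C_\mu$. Call $\mu\neq\nu$ adjacent if some
$e_{bc}\otimes1$ has a nonzero block from $\nu$ to $\mu$. In this case
\begin{equation}\label{ratio}
(u+r)\rho_\nu=(u-r)\rho_\mu,\qquad r=(C_\mu-C_\nu)/2.
\end{equation}
Adjacent highest weights differ by a root. So the diagrams $\mu$ and $\nu$ are obtained from one
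diagram by adding two different boxes, and $C_\mu-C_\nu$ is the difference of the contents of these
boxes. The contents of two addable boxes differ by at least $2$, hence $|r|\geq1$.

The adjacency graph is connected, since $V\otimes W$ is irreducible over $\gl_n\oplus\gl_n$.
Hence every $\rho_\mu$ is a product of fewer than $\dim V$ factors $(u-r)/(u+r)$ with $r$ real and
$|r|\geq1$. Such a factor is unimodular on $i\R$, and its modulus lies between $1/9$ and $9$ for
$|\operatorname{Re}u|\leq3/4$. Finally, for $W=V$ and $u=0$ the flip also satisfies \eqref{XXR}, and
\eqref{ratio} determines a solution from its eigenvalue on the highest component.
\end{proof}

Let $\mathsf R(u)=R^p_\ell(u)$. The transfer matrices
\[
t(u)=\tr_0\mathsf R^{(01)}(u)\cdots\mathsf R^{(0L)}(u)\in\End(V^{\otimes L})
\]
commute with each other \cite{KRS} and with $g^{\otimes L}$, and $t(0)$ is a cyclic shift.
Define the commuting charges $H_1,H_2,\dots$ by the expansion
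\begin{equation}\label{charges}
t(0)^{-1}t(ix)=\exp\Bigl(i\sum_{r\geq1}H_r\,\frac{x^r}{r!}\Bigr).
\end{equation}

\begin{ex}
For $V=\C^n$ we have $\mathsf R(u)=(u+P)/(u+1)$ and $H_1=\sum_j(P^{(j,j+1)}-1)$.
For $n=2$, the operator $H_1$ is the integrable Hamiltonian of spin $\ell/2$ studied in \cite{Ba}.
\end{ex}

The next lemma is standard, see \cite{Lu}.

\begin{lemm}\label{local}
For $L>r$, the charge $H_r$ is the sum of the $L$ cyclic translates of a self-adjoint operator on
$V^{\otimes(r+1)}$ that does not depend on $L$.
\end{lemm}

\begin{proof}
Give the factor $\mathsf R^{(0j)}$ its own argument $ix_j$. If $x_L=0$, the left-hand side of
\eqref{charges} becomes
$\check{\mathsf R}^{(12)}(ix_1)\cdots\check{\mathsf R}^{(L-1,L)}(ix_{L-1})$, where
$\check{\mathsf R}=P\mathsf R=\mathsf RP$. By Lemma \ref{Rlemma}, $\log\check{\mathsf R}(ix)$ is a
series in $x$ with skew-adjoint coefficients and no constant term. Apply the Campbell--Hausdorff
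formula to the logarithm of the product. The coefficient of a monomial in $x_1,\dots,x_{L-1}$ is
skew-adjoint. It vanishes unless the indices of its variables form an interval $j,\dots,k$, and
then it is an operator on the sites $j,\dots,k+1$ that depends only on the sequence of exponents.
A monomial of degree $r<L$ in $x_1,\dots,x_L$ omits some variable, so by cyclic symmetry this
describes all such monomials.
\end{proof}

Fix $N\geq1$ and $\bz=(\zeta_1,\dots,\zeta_N)\in\C^N$ with $|\bz|=\max|\zeta_j|\leq1/8$. Label the
factors of $V^{\otimes2N}$ by $1,\bar1,\dots,N,\bar N$. Let $\widetilde R^a_m(u)$ be obtained from
$R^a_m(u)^{-1}$ by transposition in a fixed orthonormal basis of $V$. For
$|\operatorname{Im}x|\leq5/8$, define the quantum transfer matrices
\[
\Theta^a_m(x;\bz)=\tr_0\Bigl(g^{(0)}\overset{\rightarrow}{\prod_{1\leq j\leq N}}
R^a_m(ix+i\zeta_j)^{(j0)}\,\widetilde R^a_m(ix)^{(\bar j0)}\Bigr)\in\End(V^{\otimes2N}),
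\]
where the factor $0$ is $W^a_m$. They equal $1$ for $m=0$, $a=0$ or $a=n$. Define $D(\bz)\in\cB$ by
\begin{equation}\label{Dzeta}
D(\bz)^a_m(x)=-i\,\delta_{ap}\sum_{j=1}^N\int_0^{\zeta_j}\eps_m(x+x')\,dx'.
\end{equation}

\begin{prop}\label{fusion}
For fixed $\bz$, the operators $\Theta^a_m(x)=\Theta^a_m(x;\bz)$ commute for all $a,m,x$. For real
$x$, $1\leq a<n$ and $m\geq1$,
\begin{equation}\label{Thetarel}
\Theta^a_m(x+\tfrac i2)\,\Theta^a_m(x-\tfrac i2)=\Theta^a_{m+1}(x)\,\Theta^a_{m-1}(x)
+e^{D(\bz)^a_m(x)}\,\Theta^{a+1}_m(x)\,\Theta^{a-1}_m(x).
\end{equation}
\end{prop}

\begin{proof}
Let $\widetilde T_V(v)$ be the transpose in $V$ of $T_V(v)^{-1}$. It has property (F1) as well,
because inversion and transposition both reverse the order. So does the ordered product
$\mathcal M=\prod_jT_V^{(j)}(u_j)\,\widetilde T_V^{(\bar j)}(v_j)$, where $u_j,v_j$ are variables.
Hence $W\mapsto\tr_W(g\mathcal M)$ is a ring homomorphism on the Grothendieck ring. Its values
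commute and satisfy \eqref{Tsys}. Divide the value on $W^a_m[z]$ by
$\prod_j\varphi^a_m(u_j-z)/\varphi^a_m(v_j-z)$. By \eqref{phirel}, this only introduces the factor
$\prod_j\bigl(\psi_m(v_j-z)/\psi_m(u_j-z)\bigr)^{\delta_{ap}}$ in the last term of \eqref{Tsys}.
Now set $u_j=i\zeta_j$, $v_j=0$ and $z=-ix$.
\end{proof}

Consider the partition function
\[
Z_L(\bz)=\tr_{V^{\otimes L}}\Bigl(g^{\otimes L}\prod_{j=1}^Nt(i\zeta_j)\,t(0)^{-1}\Bigr).
\]

\begin{prop}\label{lead}
There are $\delta,C>0$ such that for $|\bz|<\delta$ the operators $\Theta^a_m(x;\bz)$ have a common
eigenvector with the following properties. Its eigenvalues $\Lambda^a_m(x;\bz)$ are holomorphic for
$|\operatorname{Im}x|<5/8$, $|\bz|<\delta$, and for all $a,m,x,L$,
\[
\bigl|\Lambda^a_m(x;\bz)/\chi^a_m-1\bigr|\leq C|\bz|,\qquad
\bigl|Z_L(\bz)/\Lambda^p_\ell(0;\bz)^L-1\bigr|\leq C\,2^{-L}.
\]
\end{prop}

\begin{proof}
Let $\Theta(\bz)=\Theta^p_\ell(0;\bz)$. We have $t(0)^{-1}=\tr_0P^{(0L)}\cdots P^{(01)}$, and
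transposing in the factor $0$ gives
$t(0)^{-1}=\tr_0\widetilde R^p_\ell(0)^{(01)}\cdots\widetilde R^p_\ell(0)^{(0L)}$.
Taking the traces over the $L$ sites first, we get $Z_L(\bz)=\tr\Theta(\bz)^L$.

Since $Z_L(0)=(\chi^p_\ell)^L$ for all $L\geq1$, the only nonzero eigenvalue of $\Theta(0)$ is
$\chi^p_\ell$, and it is algebraically simple. So for small $\bz$ the operator $\Theta(\bz)$ has a
simple eigenvalue near $\chi^p_\ell$, and all other eigenvalues are less than half of it in modulus.
This gives the second estimate. The corresponding spectral projector $\Pi(\bz)$ is holomorphic, has
rank one, and commutes with all $\Theta^a_m(x;\bz)$. Thus its image is a common eigenline, with the
eigenvalues $\Lambda^a_m=\tr(\Pi\,\Theta^a_m)$.

Let $\iota=\sum_kv_k\otimes v_k$, where $(v_k)$ is the chosen basis of $V$. The identity $RR^{-1}=1$
means that $R^a_m(u)^{(j0)}\widetilde R^a_m(u)^{(\bar j0)}$ fixes $\iota\otimes w$ for every
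$w\in W^a_m$. Hence $\Theta^a_m(x;0)\,\iota^{\otimes N}=\chi^a_m\,\iota^{\otimes N}$. In particular,
$\iota^{\otimes N}$ spans the image of $\Pi(0)$, and $\Lambda^a_m(x;0)=\chi^a_m$.

The operator $g$ is positive on $W^a_m$, so $\|\tr_0(g^{(0)}A)\|\leq\chi^a_m\|A\|$ for any $A$.
Transposition in $V$ increases the norm by a factor depending only on $\dim V$. By Lemma
\ref{Rlemma}, the functions $\Lambda^a_m/\chi^a_m$ are therefore bounded uniformly in $a,m,x$ and
small $\bz$. The Schwarz lemma in $\bz$ gives the first estimate.
\end{proof}

\section{Integral equations}

Given $D\in\cB$, we study the following equation for an admissible family $\tau$:
\begin{equation}\label{taueq}
\tau=s*\log\bigl(e^{\hh\tau}+e^{D+\vv\tau}\bigr).
\end{equation}
By \eqref{Qsys}, $\tau=\log\chi$ is a solution for $D=0$. We start with the linearized equation.
For a family $\eta$ with values in $[0,1]$, set
\[
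M_\eta f=s*\bigl((1-\eta)\,\hh f+\eta\,\vv f\bigr).
\]
This operator preserves positivity, and $M_\eta1\leq1$. The constant family
$\kappa^a_m=a(n-a)/2$ satisfies
\begin{equation}\label{kappa}
\hh\kappa\leq2\kappa,\qquad\vv\kappa=2\kappa-1.
\end{equation}

\begin{lemm}\label{maxpr}
{\rm(a)} If $f\in\cB$ is real and $f\leq M_\eta f$, then $f\leq0$.

{\rm(b)} For every $\phi\in\cB$, the equation $f=M_\eta f+s*(\eta\phi)$ has a unique solution
$f=G_\eta\phi$ in $\cB$, and $\|G_\eta\phi\|\leq n^2\|\phi\|/8$.
\end{lemm}

\begin{proof}
(a) Let $\Psi^a_m=\kappa^a_m+\sqrt m$ and $\gamma_m=2\sqrt m-\sqrt{m+1}-\sqrt{m-1}\in(0,1)$.
Both $\hh\Psi$ and $\vv\Psi$ are at most $2\Psi-\gamma$, so $M_\eta\Psi\leq\Psi-\gamma/2$.
Suppose $\sup f>0$. Then $S=\sup(f-\epsilon\Psi)>0$ for some $\epsilon>0$. Since $\Psi^a_m\to\infty$
as $m\to\infty$, there are $a,m$ with $S=\sup_x(f-\epsilon\Psi)^a_m(x)$. But
\[
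f-\epsilon\Psi\leq M_\eta(f-\epsilon\Psi)-\epsilon\gamma/2\leq S-\epsilon\gamma/2,
\]
a contradiction.

(b) By \eqref{kappa}, $s*\eta\leq\kappa-M_\eta\kappa$. Hence
$\sum_{k\geq0}M_\eta^k(s*\eta)\leq\kappa\leq n^2/8$. So the series $\sum_kM_\eta^k(s*(\eta\phi))$
converges pointwise to a solution with the stated bound. The solution is continuous, being the
convolution of $s$ with a bounded function. Uniqueness follows from (a).
\end{proof}

Let $A,B$ be nonnegative families such that $\log\bigl((yA+B)/(y+1)\bigr)\in\cB$. By \eqref{Qsys},
the map
\[
F(\tau)=s*\log\bigl(Ae^{\hh\tau}+Be^{\vv\tau}\bigr)
\]
preserves the set of real admissible families. It is monotone increasing.

\begin{lemm}\label{compare}
Let $\tau_1,\tau_2$ be real admissible families with $\tau_1\leq F(\tau_1)$ and
$F(\tau_2)\leq\tau_2$. Then $F$ has exactly one real admissible fixed point $\tau$, and
$\tau_1\leq\tau\leq\tau_2$.
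\end{lemm}

\begin{proof}
The function $(\xi,\xi')\mapsto\log(Ae^\xi+Be^{\xi'})$ is convex. Hence
\[
\tau_1-\tau_2\leq F(\tau_1)-F(\tau_2)\leq M_\eta(\tau_1-\tau_2),\qquad
\eta=\frac{Be^{\vv\tau_1}}{Ae^{\hh\tau_1}+Be^{\vv\tau_1}},
\]
and $\tau_1\leq\tau_2$ by Lemma \ref{maxpr}. Applied to two fixed points, this gives uniqueness.
The iterates $F^k(\tau_1)$ increase and stay below $\tau_2$. Their limit is a fixed point by
dominated convergence.
\end{proof}

\begin{prop}\label{analytic}
For every real $D\in\cB$, equation \eqref{taueq} has a unique real admissible solution $\tau[D]$.
There is $\delta_n>0$, depending only on $n$, such that $D\mapsto\tau[D]-\log\chi$ extends to a
holomorphic map from $\{D\in\cB:\|\operatorname{Im}D\|<\delta_n\}$ to $\cB$. For small complex $D$,
the extension is the only solution of \eqref{taueq}, with the principal branch of the logarithm,
for which $\|\tau-\log\chi\|$ is small.
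\end{prop}

\begin{proof}
By \eqref{Qsys} and \eqref{kappa}, Lemma \ref{compare} applies with $A=1$, $B=e^D$,
$\tau_1=\log\chi-\|D\|\kappa$ and $\tau_2=\log\chi+\|D\|\kappa$. This proves the first claim.

Fix a real $D$, and let $\tau=\tau[D]$ and $\eta=(1+e^{\hh\tau-\vv\tau-D})^{-1}$. The family $\tau+f$
solves \eqref{taueq} with the source $D+d$ if and only if
\begin{equation}\label{pert}
f=s*\log\bigl((1-\eta)e^{\hh f}+\eta e^{d+\vv f}\bigr).
\end{equation}
Set
\[
Q(\xi)=\eta^{-1}\log\bigl(1+\eta(e^\xi-1)\bigr)-\xi .
\]
Whatever $\eta$ is, $Q$ maps the ball $\|\xi\|<1/2$ holomorphically into the ball of radius $2$ in
$\cB$, and $Q$ vanishes to second order at zero. For small $f$ and $d$, equation \eqref{pert} reads
$f=M_\eta f+s*\bigl(\eta\,(d+Q(d+\vv f-\hh f))\bigr)$. By Lemma \ref{maxpr}, this is equivalent to
\begin{equation}\label{fixed}
f=G_\eta\bigl(d+Q(d+\vv f-\hh f)\bigr).
\end{equation}
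We have $\|G_\eta\|\leq n^2/8$, and Cauchy's estimates bound the derivative of $Q$ near zero by a
constant times $\|\xi\|$. So there are $\delta_n,\delta_n'>0$, depending only on $n$, such that for
$\|d\|<\delta_n$ the right-hand side of \eqref{fixed} is a contraction of the ball
$\|f\|\leq\delta_n'$, with constant at most $1/2$. Its fixed point is holomorphic in $d$. For real
$d$ the fixed point is real, so it equals $\tau[D+d]-\tau[D]$. The extensions obtained from different
real $D$ agree at real points, hence on overlaps. The case $D=0$ gives the last claim.
\end{proof}

\section{Main theorem}

We first convert \eqref{taueq} to the traditional form of the thermodynamic Bethe ansatz equations.
The results are stated at the end of the section.

As a matrix in the index $a$, the operator $\vv$ has the eigenvalues $2\cos(\pi k/n)$, $1\leq k<n$.
Hence $1-s*\vv$ is invertible on families with bounded components, and
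\[
\bigl((1-s*\vv)^{-1}(s*f)\bigr)^a_m=\sum_{b=1}^{n-1}s_{ab}*f^b_m,\qquad
s_{ab}=\sum_{j\geq0}(\vv^j)_{ab}\,s^{*(j+1)}>0.
\]
The Fourier transform of the matrix $(s_{ab})$ is $(2\cosh(\omega/2)-\vv)^{-1}$. Diagonalizing
$\vv$, we find
\begin{equation}\label{sab}
s_{ab}(x)=\frac2n\sum_{k=1}^{n-1}\frac{\sin(\pi ka/n)\sin(\pi kb/n)}{\sin(\pi k/n)}\;
\frac{\sinh\bigl(2\pi(1-k/n)x\bigr)}{\sinh2\pi x}.
\end{equation}

\begin{lemm}\label{Ylemma}
For real $D\in\cB$, the equation
\begin{equation}\label{Yeq}
\log Y=-(D-s*\hh D)+s*\bigl(\hh\log(1+Y)-\vv\log(1+Y^{-1})\bigr)
\end{equation}
has a unique positive solution $Y$ with $\log(Y/y)\in\cB$. For this solution,
\begin{equation}\label{tauY}
\tau[D]^a_m=\sum_{b=1}^{n-1}s_{ab}*\bigl(D^b_m+\log(1+Y^b_m)\bigr).
\end{equation}
\end{lemm}

\begin{proof}
Let $Y$ be any positive family with $\log(Y/y)\in\cB$. Let $\tau$ be the right-hand side of
\eqref{tauY}, that is,
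\begin{equation}\label{tauY2}
\tau=s*\bigl(\vv\tau+D+\log(1+Y)\bigr).
\end{equation}
The family $\tau$ is admissible, because $Y=y$, $D=0$ gives $\tau=\log\chi$.
Set $\Delta=\log Y-\hh\tau+\vv\tau+D$. Since $\hh$, $\vv$ and $s*$ commute, \eqref{tauY2} yields
\begin{equation}\label{Delta}
(1-s*\vv)\Delta=\log Y+D-s*\hh D-s*\bigl(\hh\log(1+Y)-\vv\log(1+Y^{-1})\bigr).
\end{equation}
Thus \eqref{Yeq} is equivalent to $\Delta=0$. If $\Delta=0$, then \eqref{tauY2} is \eqref{taueq}, so
$\tau=\tau[D]$ and $Y=e^{\hh\tau-\vv\tau-D}$. Conversely, this $Y$ and $\tau=\tau[D]$ satisfy
\eqref{tauY2} and $\Delta=0$.
\end{proof}

For $\bb=(\beta_1,\dots,\beta_K)$ and $L>K$, set
\[
\cF_L(\bb)=\frac1L\log\tr_{V^{\otimes L}}\Bigl(g^{\otimes L}\exp\Bigl(-\sum_{r=1}^K\beta_rH_r\Bigr)\Bigr).
\]
Below $f^{(r)}$ denotes the $r$-th derivative of a function $f$.

\begin{thrm}\label{mainth}
Let $V=W^p_\ell$ and let $\beta_1,\dots,\beta_K$ be arbitrary real numbers. The equations
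\begin{equation}\label{TBA}
\log Y^a_m=-2\pi\,\delta_{ap}\,\delta_{m\ell}\sum_{r=1}^K\beta_r\,s^{(r-1)}
+s*\log\frac{(1+Y^a_{m+1})\,(1+Y^a_{m-1})}{(1+1/Y^{a+1}_m)\,(1+1/Y^{a-1}_m)},
\qquad 1\leq a<n,\quad m\geq1,
\end{equation}
in which the factors with $m=0$, $a=0$ or $a=n$ are omitted, have a unique positive continuous
solution such that $\log(Y^a_m(x)/y^a_m)$ is bounded uniformly in $a,m,x$. The limit
$\cF(\bb)=\lim_{L\to\infty}\cF_L(\bb)$ equals
\begin{equation}\label{mainformula}
\cF(\bb)=\sum_{r=1}^K\beta_r\int_\R s_{pp}(x)\,\eps_\ell^{(r-1)}(x)\,dx
+\sum_{a=1}^{n-1}\int_\R s_{pa}(x)\log\bigl(1+Y^a_\ell(x)\bigr)\,dx .
\end{equation}
Here $y^a_m$, $\eps_\ell$, $s_{ab}$ are given by \eqref{Qsys}, \eqref{seps}, \eqref{sab}.
The function $\cF$ extends holomorphically to a tube $\max_r|\operatorname{Im}\beta_r|<\delta$,
where $\delta>0$ depends only on $n,\ell,K$.
\end{thrm}

For $K=1$ and $\beta=\beta_1$, the free energy per site at the temperature $1/\beta$ is
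$-\cF(\beta)/\beta$. For $g=1$, the specific heat is $\beta^2\cF''(\beta)$.

\begin{thrm}\label{lowth}
Let $g=1$ and $K=1$. Set
\[
e_0=-\int_\R s_{pp}(x)\,\eps_\ell(x)\,dx,\qquad c=\frac{\ell\,(n^2-1)}{\ell+n}.
\]
Then the smallest eigenvalue of $H_1/L$ tends to $e_0$ as $L\to\infty$. As $\beta\to+\infty$,
\begin{equation}\label{lowT}
\cF(\beta)=-\beta e_0+\frac{nc}{12\beta}+o(\beta^{-1}),\qquad
\beta^2\cF''(\beta)=\frac{nc}{6\beta}+o(\beta^{-1}).
\end{equation}
\end{thrm}

\begin{remark}
For $n=2$, $V=\C^2$, $K=1$ and $g=1$, we have $s_{11}=s$, $y_m=m(m+2)$ and $e_0=-2\log2$. Then
\eqref{mainformula} and \eqref{TBA} become \eqref{GT1} and \eqref{GT2}. For
$g=\operatorname{diag}(e^b,e^{-b})$, the boundedness condition implies the condition
$m^{-1}\log Y_m\to2|b|$ imposed in \cite{Ta}.
\end{remark}

\begin{remark}
For $V=\C^n$ we get $c=n-1$ and Sutherland's value \cite{Su}
\[
e_0=-2\int_0^1\frac{1-t^{n-1}}{1-t^n}\,dt.
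\]
In general, $c$ is the central charge of the $SU(n)$ Wess--Zumino--Witten model of level $\ell$.
The specific heat in \eqref{lowT} is the value $\pi c/(3v\beta)$ predicted in \cite{Af,BCN}, with the
velocity $v=2\pi/n$.
\end{remark}

\begin{remark}
Let $g=1$. Since $\cF$ is finite and differentiable on $\R^K$, the G\"artner--Ellis theorem applies.
The joint eigenvalues of $H_1/L,\dots,H_K/L$, counted with multiplicities, satisfy a large deviation
principle with the entropy $\inf_{\bb}\bigl(\cF(\bb)+\sum_r\beta_re_r\bigr)$ at the point
$(e_1,\dots,e_K)$. In this sense equations \eqref{TBA} count the eigenvectors of the chain correctly.
\end{remark}

\section{Proof of Theorem \ref{mainth}}\label{proofth}

Two lemmas are needed. The first collects general facts about one-dimensional spin systems.

\begin{lemm}\label{araki}
The limit $\cF(\bb)$ exists and is real analytic on $\R^K$. The Taylor coefficients of $\cF_L$ at
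$\bb=0$ converge to those of $\cF$.
\end{lemm}

\begin{proof}
Araki's theorem \cite{Ar} says that for a chain with a translation invariant self-adjoint
interaction of finite range, the limit of $L^{-1}\log$ of the partition function exists and is a real
analytic function of the interaction. Boundary conditions change $L^{-1}\log$ of the partition
function by $O(1/L)$. The theorem applies by Lemma \ref{local}, since $g^{\otimes L}$ is the
exponential of a self-adjoint one-site interaction commuting with the charges.

For the second claim, write $-\sum_r\beta_rH_r=\sum_{j\in\mathbb Z/L}h_j$, where $h_j$ acts on the
sites $j,\dots,j+K$. For small complex $\bb$ we have $\|h_j\|\leq\epsilon$ with $\epsilon$ small.
Expand $\exp\sum_jh_j$ and group the monomials by the set $S$ of indices that occur in them.
Take the expectation in the product state $g^{\otimes L}/(\chi^p_\ell)^L$. The contribution of $S$
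factorizes over its connected components, two indices being linked if the supports overlap.
A component $S'$ contributes at most $(e^\epsilon-1)^{|S'|}$ in modulus. This is a polymer expansion,
and for small $\epsilon$ it satisfies the convergence criterion of \cite{KP} uniformly in $L$.
Hence the $\cF_L$ are holomorphic and uniformly bounded in a fixed complex neighbourhood of zero.
They converge at real points, so by Vitali's theorem they converge near zero with all derivatives.
\end{proof}

\begin{lemm}\label{smallz}
For each $N$, uniformly in $\bz$ near zero,
\[
\lim_{L\to\infty}\frac1L\log Z_L(\bz)=\tau[D(\bz)]^p_\ell(0).
\]
\end{lemm}

\begin{proof}
By Proposition \ref{lead}, for small $\bz$ the functions $\tau^a_m(x)=\log\Lambda^a_m(x;\bz)$ are
holomorphic in the strip $|\operatorname{Im}x|<5/8$, and $\tau^a_m-\log\chi^a_m=O(|\bz|)$ uniformly in
$a,m,x$. The left-hand side of the lemma equals $\tau^p_\ell(0)$. By \eqref{Thetarel}, for real $x$,
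\[
\tau(x+\tfrac i2)+\tau(x-\tfrac i2)=\log\bigl(e^{\hh\tau}+e^{D(\bz)+\vv\tau}\bigr)(x).
\]
The logarithm is the principal one, since both sides are close to $2\log\chi$.

If $f$ is bounded and holomorphic in the strip, then
$f=s*\bigl(f(\,\cdot+\frac i2)+f(\,\cdot-\frac i2)\bigr)$ on $\R$. This follows by integrating
$f(x')/\sinh\pi(x'-x)$ along the lines $\operatorname{Im}x'=\pm1/2$. Hence $\tau$ solves \eqref{taueq}
with $D=D(\bz)$, and $\tau=\tau[D(\bz)]$ by Proposition \ref{analytic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
Define $D_{\bb}\in\cB$ by $(D_{\bb})^a_m=\delta_{ap}\sum_r\beta_r\eps_m^{(r-1)}$. By \eqref{epsrel},
equation \eqref{Yeq} for $D=D_{\bb}$ is \eqref{TBA}. So Lemma \ref{Ylemma} gives existence and
uniqueness, and shows that the right-hand side of \eqref{mainformula} equals
\[
\mathcal G(\bb)=\tau[D_{\bb}]^p_\ell(0).
\]
By Proposition \ref{analytic}, $\mathcal G$ is holomorphic in a tube of the stated form. By Lemma
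\ref{araki}, it remains to prove that $\cF$ and $\mathcal G$ have the same Taylor series at zero.

Both functions are compatible with setting the last parameters to zero. So we may take $K=N$ with
$N$ as large as we wish. Substitute
\[
\beta_r(\bz)=-\frac{i}{r!}\,(\zeta_1^r+\dots+\zeta_N^r),\qquad r=1,\dots,N.
\]
The charges commute, so \eqref{charges} and \eqref{Dzeta} give
\[
\frac1L\log Z_L(\bz)=\cF_L(\bb(\bz))+O(|\bz|^{N+1}),\qquad
D(\bz)=D_{\bb(\bz)}+O(|\bz|^{N+1}).
\]
Let $L\to\infty$ in the Taylor coefficients of degree at most $N$, using Lemmas \ref{araki} and
\ref{smallz}. We obtain that the series $\cF(\bb(\bz))$ and $\mathcal G(\bb(\bz))$ agree up to degree
$N$ in $\bz$. The first $N$ power sums in $N$ variables are algebraically independent. Hence $\cF$ and
$\mathcal G$ have the same coefficient of $\prod_r\beta_r^{k_r}$ whenever $\sum_rrk_r\leq N$.
Since $N$ is arbitrary, the Taylor series coincide. Theorem \ref{mainth} is proved.
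\end{proof}

\section{Proof of Theorem \ref{lowth}}\label{prooflow}

In this section $g=1$, and $C$ denotes constants depending only on $n,p,\ell$. We have
\[
\chi^a_m=\prod_{j=1}^a\prod_{k=1}^{n-a}\frac{m+j+k-1}{j+k-1},\qquad y^a_m=\frac{m(m+n)}{a(n-a)}.
\]
For $0\leq m\leq\ell$, let $\bar\chi^a_m$ be the same product with each integer $r$ in the numerator
and the denominator replaced by $\sin\bigl(\pi r/(n+\ell)\bigr)$. These numbers are the traces on
$W^a_m$ of the matrix with the eigenvalues $e^{\pi i(n+1-2k)/(n+\ell)}$, $k=1,\dots,n$, so they satisfy
\eqref{Qsys} for $m<\ell$. They are positive, and $\bar\chi^a_\ell=1$. Let
\[
\cL(t)=-\frac12\int_0^t\Bigl(\frac{\log(1-t')}{t'}+\frac{\log t'}{1-t'}\Bigr)dt'
\]
be the Rogers dilogarithm, so that $\cL(1)=\pi^2/6$. We will use Kirillov's identity \cite{Ki,Na},
which is trivial for $\ell=1$:
\begin{equation}\label{kirillov}
\sum_{a=1}^{n-1}\sum_{m=1}^{\ell-1}\cL\Bigl(\frac{\bar\chi^{a+1}_m\bar\chi^{a-1}_m}{(\bar\chi^a_m)^2}\Bigr)
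=\frac{\pi^2}6\,(c-n+1).
\end{equation}

Let $\cE^1,\dots,\cE^{n-1}$ be nonnegative continuous functions on $\R$. We also allow all of them to
be identically $+\infty$. Set $\cE^a_m=\delta_{m\ell}\,\cE^a$ and consider the equation
\begin{equation}\label{Eeq}
\tau=s*w,\qquad w=\log\bigl(e^{\hh\tau-\cE}+e^{\vv\tau}\bigr).
\end{equation}
For a solution $\tau$, set $Y=e^{\hh\tau-\vv\tau-\cE}$. For $\cE^a=0$, a solution is $\tau_+=\log\chi$.
For $\cE^a=+\infty$, a solution is
\[
(\tau_-)^a_m=\log\bar\chi^a_m\quad(m\leq\ell),\qquad(\tau_-)^a_m=\log\chi^a_{m-\ell}\quad(m\geq\ell).
\]
Since $(\tau_+-\tau_-)^a_m=O(1/m)$, the family $\tau_-$ is admissible.

\begin{lemm}\label{Elemma}
Equation \eqref{Eeq} has a unique real admissible solution. It is a nonincreasing function of $\cE$,
and
\[
\tau_-\leq\tau\leq\tau_+,\qquad Y^a_m\leq Cm^2,\qquad Y^a_\ell\leq Ce^{-\cE^a}.
\]
\end{lemm}

\begin{proof}
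Apply Lemma \ref{compare} with $A=e^{-\cE}$, $B=1$, $\tau_1=\tau_-$ and $\tau_2=\tau_+$.
Monotonicity follows from the same lemma, with the solution for a larger $\cE$ taken as $\tau_1$.
The bounds on $Y$ hold because $\|\tau-\log\chi\|\leq C$.
\end{proof}

\begin{lemm}\label{kink}
Let $\cE^a(x)=\mu_ae^{-2\pi x/n}$ with $\mu_a>0$. Then
\[
\sum_{a=1}^{n-1}\int_\R\cE^a\log(1+Y^a_\ell)\,dx=\frac{\pi nc}{12}.
\]
\end{lemm}

\begin{proof}
Since $\cE$ decreases in $x$, comparing $\tau$ with its translates shows that $\tau$ is nondecreasing
in $x$. Hence so is $w$, and both are smooth. The limits of $\tau$ as $x\to+\infty$ and $x\to-\infty$
solve \eqref{Eeq} with $\cE^a=0$ and $\cE^a=+\infty$. So they equal $\tau_+$ and $\tau_-$, and
\begin{equation}\label{var}
\int_\R|(w^a_m)'|\,dx=2(\tau_+-\tau_-)^a_m=O(1/m).
\end{equation}
Set $\alpha=w-s*\vv w$ and $\bar\alpha=w-s*\hh w$. Then $\log(1+Y)=\alpha$ and
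$\log(1+Y^{-1})=\bar\alpha+\cE$. Therefore
\begin{equation}\label{dL}
-2\,\frac d{dx}\,\cL\Bigl(\frac1{1+Y}\Bigr)=(\cE\alpha'-\alpha\cE')+(\bar\alpha\alpha'-\alpha\bar\alpha').
\end{equation}
Integrate over $\R$, sum over all $a$ and $m\leq J$, and let $J\to\infty$.

At $x=+\infty$ we have $Y^a_m=y^a_m$. At $x=-\infty$ we have $Y^a_m=y^a_{m-\ell}$ for $m>\ell$ and
$Y^a_\ell=0$, while for $m<\ell$ the value of $1/(1+Y^a_m)$ is the argument of $\cL$ in
\eqref{kirillov}. The terms with $m>\ell$ at $-\infty$ cancel those with $m\leq J-\ell$ at $+\infty$,
and the remaining terms at $+\infty$ tend to zero. So by \eqref{kirillov} the left-hand side of
\eqref{dL} contributes
\[
2\Bigl(\frac{\pi^2}6(c-n+1)+(n-1)\frac{\pi^2}6\Bigr)=\frac{\pi^2c}3.
\]

By Lemma \ref{Elemma}, $\cE^a\alpha^a_\ell$ vanishes at both infinities. Integrating by parts, we see
that the first bracket in \eqref{dL} contributes $\frac{4\pi}n\sum_a\int\cE^a\alpha^a_\ell\,dx$.

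In the second bracket, substitute $\alpha'=(1-s*\vv)w'$ and $\bar\alpha'=(1-s*\hh)w'$, and move these
operators to the other factor. This is allowed because $s$ is even, the components of $w'$ are
integrable, and those of $\alpha,\bar\alpha$ are bounded. Since
$(1-s*\vv)\bar\alpha=(1-s*\hh)\alpha$, only the boundary term of the summation over $m$ survives:
\[
\sum_a\int_\R\Bigl((s*\alpha^a_J)\,(w^a_{J+1})'-(s*\alpha^a_{J+1})\,(w^a_J)'\Bigr)dx.
\]
It is $O(J^{-1}\log J)$ by Lemma \ref{Elemma} and \eqref{var}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowth}]
Let $\beta>0$ and let $Y$ be the solution of \eqref{TBA}. Set
\[
\tau^a_m=\sum_bs_{ab}*\log(1+Y^b_m),\qquad\cE^a=2\pi\beta\,s_{ap}.
\]
The family $\tau$ is admissible. Formula \eqref{Delta} for $D=0$, together with \eqref{TBA}, gives
$\log Y=\hh\tau-\vv\tau-\cE$. Thus $\tau$ is the solution of \eqref{Eeq}, and the two meanings of $Y$
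agree. By \eqref{mainformula} and Lemma \ref{Elemma},
\[
\cF(\beta)+\beta e_0=\tau^p_\ell(0)\in[0,\log\dim V].
\]
If $e_L$ is the smallest eigenvalue of $H_1/L$, then $\cF_L(\beta)+\beta e_L$ lies in the same
interval. Letting $L\to\infty$ and then $\beta\to\infty$, we get $e_L\to e_0$.

Since $\cE$ is even, so is $Y$. Hence
\begin{equation}\label{Phi}
\Phi(\beta):=\beta\bigl(\cF(\beta)+\beta e_0\bigr)=\frac1\pi\sum_a\int_0^\infty\cE^a\log(1+Y^a_\ell)\,dx.
\end{equation}
By \eqref{sab}, $2\pi s_{ap}(x)e^{2\pi x/n}$ has a limit $\mu_a>0$ as $x\to+\infty$. As $s_{ap}>0$,
this function lies between two positive constants for $x\geq0$. Shift the variable $x$ by
$\frac n{2\pi}\log\beta$. On the shifted domain of integration,
\begin{equation}\label{twosided}
C^{-1}e^{-2\pi x/n}\leq\cE^a(x)\leq Ce^{-2\pi x/n},
\end{equation}
and $\cE^a(x)\to\mu_ae^{-2\pi x/n}$ for every $x$ as $\beta\to\infty$. For fixed $a,m$, the functions
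$w^a_m$ are bounded uniformly in $\beta$, so the functions $\tau^a_m$ are uniformly bounded and
equicontinuous. Any limit point of the shifted families $\tau$ lies between $\tau_-$ and $\tau_+$, and
by dominated convergence it solves \eqref{Eeq} with $\cE^a=\mu_ae^{-2\pi x/n}$. By uniqueness, $\tau$
converges pointwise to the solution considered in Lemma \ref{kink}. The integrands in \eqref{Phi} are
at most $C\cE^ae^{-\cE^a}$, and \eqref{twosided} gives an integrable majorant. Therefore
$\Phi(\beta)\to nc/12$, which is the first formula in \eqref{lowT}.

To differentiate this asymptotics, we bound $\Phi(\beta(1+\lambda))$ for small complex $\lambda$.
Let $\eta=1/(1+Y)$. The family $\tau+f$ solves \eqref{Eeq} with the source $(1+\lambda)\cE$ if and
only if $f$ solves \eqref{pert} with
\[
d=\log\bigl(1+Y\,(e^{-\lambda\cE}-1)\,e^{\hh f-\vv f}\bigr).
\]
For $|\lambda|\leq1/2$, Lemma \ref{Elemma} gives
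$|Y(e^{-\lambda\cE}-1)|\leq C|\lambda|\,\cE e^{-\cE/2}$. So for small $\lambda$ and $\|f\|\leq1$, the
family $d\in\cB$ is holomorphic in $(f,\lambda)$, and $\|d\|\leq C|\lambda|$. By Cauchy's estimates,
its derivative in $f$ is $O(|\lambda|)$ for $\|f\|\leq1/2$. Thus the right-hand side of \eqref{fixed}
is still a contraction of a small ball. We obtain a solution $f$ with $\|f\|\leq C|\lambda|$,
holomorphic in a disc $|\lambda|<\lambda_0$ that does not depend on $\beta$. For real $\lambda$, the
family $\tau+f$ is the solution given by Lemma \ref{Elemma}.

The corresponding family $\widehat Y=Ye^{\hh f-\vv f-\lambda\cE}$ satisfies
\[
|\widehat Y^a_\ell|\leq Ce^{-\cE^a/2},\qquad|\widehat Y^a_\ell-Y^a_\ell|\leq C|\lambda|.
\]
After decreasing $\lambda_0$, we have $\operatorname{Re}\widehat Y^a_\ell>-1/2$, so
$\log(1+\widehat Y^a_\ell)$ is holomorphic in $\lambda$ and bounded by $Ce^{-\cE^a/2}$. By \eqref{Phi}
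and \eqref{twosided}, the functions $\lambda\mapsto\Phi(\beta(1+\lambda))$ are holomorphic and bounded
in the disc, uniformly in $\beta$. They tend to $nc/12$ for real $\lambda$. By Vitali's theorem,
$\beta\Phi'(\beta)$ and $\beta^2\Phi''(\beta)$ tend to zero. Hence
\[
\beta^3\cF''(\beta)=2\Phi(\beta)-2\beta\Phi'(\beta)+\beta^2\Phi''(\beta)\longrightarrow\frac{nc}6 .
\]
Theorem \ref{lowth} is proved.
\end{proof}

\end{document}
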